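\documentclass[11pt,oneside]{amsart}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,esint}
\allowdisplaybreaks
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\cR}{\mathcal R}
\newcommand{\cK}{\mathcal K}
\newcommand{\cM}{\mathcal M}
\newcommand{\cH}{\mathcal H}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\Rm}{Rm}
\DeclareMathOperator{\RCD}{RCD}
\DeclareMathOperator{\CD}{CD}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\sym}{sym}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\id}{id}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{question}{Question}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

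\title[Smoothing synthetic curvature bounds]{Smoothing synthetic lower curvature bounds in dimension three via regularizing Ricci flow}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We show that the three-dimensional Ricci flow preserves synthetic lower bounds on the Ricci and sectional curvature for initial metrics that are only continuous, or only close to a smooth metric in the bilipschitz sense. Hence a continuous metric on a closed $3$-manifold satisfies $\CD(K,3)$, or has Alexandrov curvature at least $\kappa$, if and only if it is a uniform limit of smooth metrics with the same bound. The argument is local. It shows that every three-dimensional Alexandrov space without boundary can be smoothed, with a lower sectional curvature bound, away from a closed set of dimension at most one.
\end{abstract}
\maketitle

\section{Introduction}

A singular space may have curvature bounded below in two senses: it may satisfy a synthetic inequality, or it may be a limit of smooth manifolds that have the bound. The smoothing problem asks whether the first implies the second. Following work of Gromov \cite{Gro} and Bamler \cite{Bam}, Burkhardt-Guim \cite{BG} constructed a \emph{regularizing Ricci flow} from any $C^0$ metric on a closed manifold. She used it to define a pointwise lower bound on the scalar curvature, and proved that this bound is preserved by the flow and is equivalent to uniform approximability.

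For the sectional and Ricci curvature, the synthetic notions come from outside the theory of Ricci flow. They are the Alexandrov condition \cite{BGP} and the conditions $\CD$ and $\RCD$ \cite{LV,St2,AGS}. The smoothing problem is classical for surfaces, where Richard \cite{Ri} also solved it by Ricci flow. In dimension three the flow preserves both kinds of lower bound for smooth metrics \cite{Ha1}. It has been started from noncollapsed limits of smooth manifolds by Simon \cite{Sim2}, Simon--Topping \cite{ST} and Bamler--Cabezas-Rivas--Wilking \cite{BCW}, but these results take an approximating sequence as given. Lebedeva--Matveev--Petrunin--Shevchishin \cite{LMPS} produced such a sequence for nonnegatively curved polyhedral $3$-manifolds. To our knowledge, the problem has remained open even for continuous Riemannian metrics.

For a three-dimensional space with a synthetic bound, one would like to have:
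\begin{enumerate}
\item \textbf{Preservation.} The Ricci flow from the space satisfies the bound classically at positive times.
\item \textbf{Approximation.} The space is a limit of smooth manifolds with the bound.
\item \textbf{Locality.} A region can be smoothed whatever the singularities elsewhere.
\end{enumerate}
We establish these statements for the following regions.

\begin{definition}
An open subset $U$ of a metric space $(X,d)$ is \emph{$\eps$-Euclidean} if it carries the structure of a smooth Riemannian $3$-manifold $(U,\bar g)$ such that $d$ is locally $(1+\eps)$-bilipschitz to $d_{\bar g}$.
\end{definition}

We write $K_-=\max\{-K,0\}$. The $\RCD$ condition always refers to the Hausdorff measure $\cH^3$.

\begin{theorem}\label{thm:global}
For every $\delta>0$ there is $\eps>0$ with the following property. Let $(X,d)$ be a compact $\eps$-Euclidean $\RCD(K,3)$ space. Then there is a smooth Ricci--DeTurck flow $(g(t))_{t\in(0,T]}$ on $X$ such that $d_{g(t)}\to d$ uniformly as $t\to0$ and
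\[
|\Rm(g(t))|\le\delta/t,\qquad \Ric(g(t))\ge K-\delta K_-.
\]
If $X$ is an Alexandrov space of curvature at least $\kappa$, then also $\sec(g(t))\ge\kappa-\delta\kappa_-$.
\end{theorem}

Nonnegative bounds are thus preserved exactly. For continuous metrics there is no loss for either sign, and we obtain the Ricci and sectional counterparts of the equivalences in \cite{BG}.

\begin{corollary}\label{cor:C0}
For a continuous metric $g$ on a closed $3$-manifold $M$, the following are equivalent:
\begin{enumerate}
\item[(a)] $(M,d_g,\mathrm{vol}_g)$ satisfies $\CD(K,3)$;
\item[(b)] the regularizing Ricci flow $\tilde g(t)$ of $g$ satisfies $\liminf_{t\to0}\min_M\Ric(\tilde g(t))\ge K$;
\item[(c)] $g$ is a uniform limit of smooth metrics with $\Ric\ge K$.
\end{enumerate}
The same is true with ``Alexandrov curvature at least $\kappa$'' in (a), and with $\sec$ and $\kappa$ in place of $\Ric$ and $K$ in (b) and (c).
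\end{corollary}

Theorem \ref{thm:global} has a local version.

\begin{theorem}\label{thm:local}
For every $\delta>0$ there is $\eps>0$ with the following property. Let $U$ be an $\eps$-Euclidean subset of an $\RCD(K,3)$ space $X$, and let $\Omega\Subset U$ be open. Then there is a smooth Ricci--DeTurck flow $(g(t))_{t\in(0,T]}$ on $\Omega$ such that $d_{g(t)}\to d$ uniformly in a neighborhood of each point, $|\Rm|\le\delta/t$, and
\[
\Ric(g(t))\ge K-\delta K_--O(t^m)\qquad\text{for every }m.
\]
If $X$ is an Alexandrov space of curvature at least $\kappa$, then also $\sec(g(t))\ge\kappa-\delta\kappa_--O(t^m)$.
\end{theorem}

This applies to an arbitrary three-dimensional Alexandrov space $X$. Let $X_\tau$ be the open set of points whose space of directions has area greater than $4\pi-\tau$.

\begin{corollary}\label{cor:alex}
For every $\delta>0$ there is $\tau>0$ such that the conclusion of Theorem \ref{thm:local} holds with $U=X_\tau$ in every three-dimensional Alexandrov space $X$ of curvature at least $\kappa$. If $X$ has no boundary, then $X\setminus X_\tau$ has Hausdorff dimension at most one. If $X=X_\tau$ is compact, then $X$ is a Gromov--Hausdorff limit of closed $3$-manifolds with $\sec\ge\kappa-\delta\kappa_-$.
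\end{corollary}

Singular points may be dense in $X_\tau$; see \cite{OS}.

Preservation of weak curvature bounds is usually proved under a Sobolev hypothesis on the metric, as in \cite{JSZ,LLS} for the scalar curvature. Here there is none, and the only a priori estimate is the critical one, $|\Rm|\le\delta/t$. Linearizing the synthetic condition makes an error at each of infinitely many scales, and these errors need not be summable. We therefore prove a \emph{relative} estimate: the failure of the bound at time $t$ is a small multiple of an average of $|R|$ over later times (Proposition \ref{prop:pinch}). In dimension three, the scalar curvature and the least Ricci and sectional curvatures are supersolutions of one linear equation. So the relative error does not accumulate, and the dissipation in the equation for $R$ forces it to vanish.

Several ingredients have precedents. Harmonic almost-isometries and the segment inequality come from \cite{CC}, and Lemma \ref{lem:chart} is a truncation argument in the spirit of \cite{FJM}. Energy estimates like those in Lemma \ref{lem:linear} appear in \cite{DSS}. Pairing curvature with an adjoint solution is used in \cite{BCW,JSZ}, and our last step is an integrated form of Hamilton--Ivey pinching \cite{Ha2}.

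We do not settle the whole three-dimensional smoothing problem. The following questions remain.

\begin{question}
Can an Alexandrov $3$-manifold be smoothed across edges and vertices with large angle deficit?
\end{question}
\begin{question}
For $\RCD(K,3)$ spaces, can the bilipschitz hypothesis be replaced by almost maximal volume density?
\end{question}

The paper is arranged as follows. In \S\ref{sec:prelim} we collect known results. In \S\ref{sec:lin} we linearize the synthetic conditions with a superlinear error. In \S\ref{sec:pinch} we prove the relative estimate. In \S\ref{sec:flow} we prove the results stated above.

\section{Preliminaries}\label{sec:prelim}

The letters $C,c,\theta$ denote positive universal constants, which may change from line to line. Constants $C'$ may depend on the space and on the other data, but not on time. We take $\delta$ smaller than a universal constant, and then $\eps$ small in terms of $\delta$. The Euclidean metric is $I$, and $B_r\subset\R^3$ is the ball about the origin. We write $j_\sigma$ for a standard radial mollifier supported in $B_\sigma$, and $f^*$ for the Hardy--Littlewood maximal function.

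\subsection{Ricci and Ricci--DeTurck flow}
For $|g-\bar g|\le1/2$, the Ricci--DeTurck flow with stationary background $\bar g$ has the form
\begin{equation}\label{eq:RDT}
\partial_tg=\bar\nabla_a(g^{ab}\bar\nabla_bg)+O\big(|\bar\nabla g|^2+|\Rm(\bar g)|\big).
\end{equation}
The next statement follows from Simon's estimates \cite{Sim1} by rescaling and interpolation; see also \cite{KL}.

\begin{theorem}\label{thm:simon}
Given $\delta>0$ there is $\eps_1\in(0,\delta)$ such that the following holds. Let $(M^3,\bar g)$ be closed, with $|\bar\nabla^m\Rm(\bar g)|\le\eps_1$ for $m\le30$. Then the flow from any smooth metric $\eps_1$-close to $\bar g$ in $C^0$ exists on $[0,1]$, and
\[
t^{m/2}|\bar\nabla^m(g(t)-\bar g)|\le\delta\qquad(0\le m\le20).
\]
For every $m$, the left side is bounded in terms of $m$ and $\bar g$.
\end{theorem}

Such a flow satisfies
\begin{equation}\label{eq:curv}
t|\Rm|+t^{3/2}|\nabla\Rm|\le C\delta.
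\end{equation}
The DeTurck vector field has norm at most $C\delta t^{-1/2}$. It generates diffeomorphisms $\chi_t$ for which $\chi_t^*g(t)$ is a Ricci flow, and
\begin{equation}\label{eq:drift}
d_{\bar g}(\chi_s(p),\chi_t(p))\le\tfrac12\sqrt t\qquad(s\le t).
\end{equation}

\subsection{Evolution of the curvature in dimension three}
Let $\square=\partial_t-\Delta$ along a Ricci flow. Let $\lambda_1\le\lambda_2\le\lambda_3$ be the eigenvalues of $\Ric$, and $k_1\le k_2\le k_3$ the principal sectional curvatures. Put
\[
V=2k_3=R-2\lambda_1,\qquad D=3\lambda_1^2+(\lambda_2-\lambda_3)^2.
\]
Then $V\ge\lambda_1$. Since $2k_1=\lambda_1+\lambda_2-\lambda_3$, we also have $D\ge\lambda_1^2+k_1^2$.

\begin{lemma}\label{lem:super}
In the sense of distributions,
\[
(\square-V)R=D,\qquad(\square-V)\lambda_1\ge0,\qquad(\square-V)k_1\ge0.
\]
\end{lemma}
\begin{proof}
The identity follows from $\square R=2|\Ric|^2$ and $VR=(\lambda_2+\lambda_3)^2-\lambda_1^2$. Hamilton's equations \cite{Ha1,Ha2} give
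\[
\square\lambda_1\ge(\lambda_2-\lambda_3)^2+\lambda_1(\lambda_2+\lambda_3)\ge V\lambda_1,\qquad\square k_1\ge2(k_1^2+k_2k_3)
\]
in the barrier sense. They hold as distributions because $\lambda_1$ and $k_1$ are semiconcave. Finally $k_1^2+k_3(k_2-k_1)\ge0$. This is clear if $k_3\ge0$, and if $k_3<0$ then both $|k_3|$ and $k_2-k_1$ are at most $|k_1|$.
\end{proof}

\subsection{Synthetic curvature bounds}\label{sec:synth}
A three-dimensional Alexandrov space of curvature at least $\kappa$ is $\RCD(2\kappa,3)$ \cite{Pet,ZZ1,KMS}. We call this the \emph{Alexandrov case}, and in it we always take $K=2\kappa$. Let $U$ be an $\eps$-Euclidean subset of an $\RCD(K,3)$ space. We use three standard facts.

\begin{enumerate}
\item[(F1)] There is a measurable Riemannian metric $g_0$ on $U$ with $|g_0-\bar g|\le C\eps$ and $\cH^3=\mathrm{vol}_{g_0}$. Outside a fixed null set, the pointwise Lipschitz constant of a function $f$ equals $|df|_{g_0}$ wherever $f$ is differentiable. The Cheeger energy is $\int|df|_{g_0}^2$. In a smooth chart, almost every segment has $d$-length equal to its $g_0$-length.
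\end{enumerate}
Indeed, $d$ has a norm as its metric differential almost everywhere, and this norm determines $\cH^3$ \cite{Kir}. It also determines the Cheeger energy \cite{Ch}. The norm is Euclidean because that energy is quadratic.
\begin{enumerate}
\item[(F2)] A harmonic function $f$ is locally Lipschitz, $|\nabla f|^2\in W^{1,2}_{\rm loc}$, and $\Delta|\nabla f|^2\ge2K|\nabla f|^2$ weakly \cite{ZZ2}.
\item[(F3)] Let $B$ be a ball of radius $r\le1$, with $|K|\le1$. For a measurable choice of geodesics $\gamma_{yz}:[0,1]\to X$ and every Borel function $f\ge0$,
\[
\int_{B\times B}\int_0^1f(\gamma_{yz}(\tau))\,d\tau\,dy\,dz\le C\,\cH^3(B)\int f.
\]
This is the segment inequality \cite{CC,vR}.
\end{enumerate}
By (F3), a Lipschitz function with $|df|_{g_0}\le L$ almost everywhere is locally $L$-Lipschitz for $d$.

\subsection{Analytic preliminaries}
For a symmetric tensor $S$ on $\R^3$, let $\cR S$ be the linearization at $I$ of the Ricci tensor, and $\cK S(\xi_1,\xi_2)$ that of $\Rm(\xi_1,\xi_2,\xi_2,\xi_1)$. Thus
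\[
\cR S(e,e)=-\tfrac12\Delta S_{ee}+\partial_e\partial_iS_{ie}-\tfrac12\partial_e^2\tr S.
\]
Both operators annihilate $\sym\nabla Z$ for every vector field $Z$.

If $S$ is smooth on $\bar B_r$, there is $Z\in W^{1,2}(B_r;\R^3)$ with
\begin{equation}\label{eq:SV}
\Big(\fint_{B_r}|S-2\sym\nabla Z|^2\Big)^{1/2}\le Cr^2\fint_{B_r}|\cR S|,\qquad\|\nabla Z\|_{L^2}\le C\|S\|_{L^2}.
\end{equation}
To see this, note that in dimension three $\cR$ is algebraically equivalent to the Saint-Venant operator. On a ball this operator has closed range from $L^2$ to $H^{-2}$, and its kernel consists of the symmetric gradients \cite{AH}. Now use $L^1\subset H^{-2}$ and Korn's inequality.

The rigidity estimate of Friesecke--James--M\"uller \cite{FJM} says that for a ball $B$ and $F\in W^{1,2}(B;\R^3)$ there is $Q\in SO(3)$ with
\begin{equation}\label{eq:FJM}
\|dF-Q\|_{L^2(B)}\le C\|\dist(dF,SO(3))\|_{L^2(B)}.
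\end{equation}
For a map $F$ from an oriented domain to $\R^3$, we let $\mathbf e(F)$ be the pointwise distance from $dF$ to the orientation-preserving linear isometries $(TM,g_0)\to\R^3$.

\section{Linearization of synthetic curvature bounds}\label{sec:lin}

Throughout this section, $B_1$ is a smooth chart in $U$ in which $d$ is $(1+C\eps)$-bilipschitz to the Euclidean distance. We assume
\begin{equation}\label{eq:chart}
g_0=I+h,\qquad|h|\le C\eps,\qquad\|h\|_{L^2(B_1)}+|K|\le\beta\le C\eps.
\end{equation}
The point of the following result is that its errors are superlinear in $\beta$, which may be far smaller than $\eps$.

\begin{proposition}\label{prop:lin}
Let $0\le\varphi\in C_c^\infty(B_{1/20})$.
\begin{enumerate}
\item[(a)] For every unit vector $e$, we have $\langle\cR h(e,e)-K,\varphi\rangle\ge-C\beta^{3/2}\|\varphi\|_{C^2}$.
\item[(b)] In the Alexandrov case, $\langle\cK h(e_1,e_2)-\kappa,\varphi\rangle\ge-C\beta^{1+\theta}\|\varphi\|_{C^3}$ for all orthonormal $e_1,e_2$.
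\item[(c)] If $r\le1/400$ and $\varphi\ge1$ on $B_{4r}$, then there is $F'\in W^{1,2}(B_{2r};\R^3)$ with
\[
\Big(\fint_{B_{2r}}\mathbf e(F')^2\Big)^{1/2}\le Cr^{-1}|\langle\tr\cR h-3K,\varphi\rangle|+Cr^2|K|+Cr^{-C}\beta^{1+\theta}\|\varphi\|_{C^2}.
\]
\end{enumerate}
\end{proposition}

Let $a^{ij}=\sqrt{\det g_0}\,g_0^{ij}$, and let $F=\id+\psi$ solve $\dv(a\nabla F)=0$ with $\psi\in W_0^{1,2}(B_1;\R^3)$. Define
\[
v^{ij}=\langle dF^i,dF^j\rangle_{g_0}-\delta^{ij}.
\]
Expanding the inverse metric gives
\begin{equation}\label{eq:v}
v=-h+2\sym\nabla\psi+q,\qquad|q|\le C(|h|^2+|\nabla\psi|^2).
\end{equation}

\begin{lemma}\label{lem:harm}
We have $\|\nabla\psi\|_{L^2}\le C\beta$, $\|\psi\|_{L^\infty}\le C\beta^{1/2}$ and $\|q\|_{L^1}\le C\beta^2$. Moreover $v\le C\beta I$ on $B_{3/4}$, and
\[
\|\nabla v\|_{L^{4/3}(B_{1/2})}+\|v\|_{L^{12/5}(B_{1/2})}\le C\beta.
\]
\end{lemma}
\begin{proof}
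Since $|a-I|\le C|h|\le C\eps$, the Calder\'on--Zygmund estimate gives $\|\nabla\psi\|_{L^p}\le C\|h\|_{L^p}$ for $p=2,4$. As $\|h\|_{L^4}\le C\beta^{1/2}$, this proves the first three bounds, and also $\|v\|_{L^2(B_1)}\le C\beta$.

For a unit vector $e$, put $v_e=v(e,e)$. Applying (F2) to $e\cdot F$ gives
\begin{equation}\label{eq:bochner}
\dv(a\nabla v_e)\ge2K(1+v_e)\sqrt{\det g_0}.
\end{equation}
Local boundedness of subsolutions yields $v_e\le C\beta$ on $B_{3/4}$. So for a suitable constant, $w=C-v_e/\beta$ satisfies $w\ge1$, $\|w\|_{L^2}\le C$ and $\dv(a\nabla w)\le C$ there. Testing with $w^{-1/5}$ times the square of a cutoff gives
\[
\int_{B_{1/2}}w^{-6/5}|\nabla w|^2\le C.
\]
The Sobolev inequality for $w^{2/5}$ now bounds $w$ in $L^{12/5}$. Finally,
\[
\int|\nabla w|^{4/3}\le\Big(\int w^{-6/5}|\nabla w|^2\Big)^{2/3}\Big(\int w^{12/5}\Big)^{1/3}\le C.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:lin}(a)]
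We have $a=I-h+\frac12(\tr h)I+O(|h|^2)$. Hence
\[
\Delta(e\cdot\psi)=\partial_ih_{ie}-\tfrac12\partial_e\tr h+\dv q',\qquad\|q'\|_{L^1}\le C\beta^2.
\]
Together with \eqref{eq:v}, this gives $|\langle\frac12\Delta v_e-\cR h(e,e),\varphi\rangle|\le C\beta^2\|\varphi\|_{C^2}$. Also
\[
\Big|\int(a-I)\nabla v_e\cdot\nabla\varphi\Big|\le C\|h\|_{L^4}\|\nabla v\|_{L^{4/3}}\|\varphi\|_{C^1}\le C\beta^{3/2}\|\varphi\|_{C^1}.
\]
Now test \eqref{eq:bochner} with $\varphi$. Its right side differs from $2K$ by $O(\beta^2)$ in $L^1$.
\end{proof}

For (b) we linearize the distance. With $\xi=z-y$, put
\[
H_S(y,z)=\int_0^1S_{y+\tau\xi}(\xi,\xi)\,d\tau.
\]

\begin{lemma}\label{lem:dist}
For $y,z\in B_{1/4}$ we have $\big|d(y,z)-|y-z|\big|\le C\beta^{1/4}$. Moreover,
\[
\int_{B_{1/10}\times B_{1/10}}\big|d(y,z)^2-|y-z|^2-H_h(y,z)\big|\,dy\,dz\le C\beta^{33/32}.
\]
\end{lemma}
\begin{proof}
For unit $e$, the function $e\cdot F$ is $(1+C\beta)$-Lipschitz for $d$ on $B_{1/4}$, and $|\psi|\le C\beta^{1/2}$. Thus $d(y,z)\ge|y-z|-C\beta^{1/2}$. Averaging the lengths of the segments $[y+w,z+w]$ over $|w|\le\sigma$ gives $d(y,z)\le|y-z|+C\sigma+C\sigma^{-3}\beta$. Taking $\sigma=\beta^{1/4}$ proves the first claim.

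Let $\gamma$ be a geodesic from $y$ to $z$, where $y,z\in B_{1/10}$. It lies in $B_{1/4}$. Apply the first claim to each term on the right of the identity
\[
|p-y-\tau\xi|^2=(1-\tau)|p-y|^2+\tau|p-z|^2-\tau(1-\tau)|\xi|^2
\]
with $p=\gamma(\tau)$. This gives
\begin{equation}\label{eq:geod}
|\gamma(\tau)-y-\tau\xi|\le C\beta^{1/8}.
\end{equation}

For almost every pair, the straight segment gives $d^2\le|\xi|^2+H_h$. For the reverse inequality, integrate $\xi\cdot F$ along $\gamma$. By (F1) and (F3), for almost every pair,
\[
\xi\cdot(F(z)-F(y))\le\tfrac12d^2+\tfrac12\int_0^1\big(|\xi|^2+v_{\gamma(\tau)}(\xi,\xi)\big)\,d\tau.
\]
By \eqref{eq:v}, the left side is $|\xi|^2+\frac12H_{v+h-q}$. Hence
\[
0\le|\xi|^2+H_h-d^2\le H_q+\int_0^1(v_{\gamma(\tau)}-v_{y+\tau\xi})(\xi,\xi)\,d\tau.
\]
Integrate over $(y,z)$ and split $v=(v-j_\sigma*v)+j_\sigma*v$. On $B_{1/4}$ we have $\|v-j_\sigma*v\|_{L^1}\le C\sigma\beta$ and $|\nabla(j_\sigma*v)|\le C\sigma^{-3}\beta$. Use the segment inequality, for $d$ and for $I$, on $q$ and on the first piece. Use \eqref{eq:geod} on the second piece. The total is at most $C(\beta^2+\sigma\beta+\sigma^{-3}\beta^{9/8})$. Take $\sigma=\beta^{1/32}$.
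\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:lin}(b)]
Let $x_i=p+\xi_i\in B_{1/10}$ for $i=1,2,3$, with $p\in B_{1/20}$, $\xi_i\ne0$ and $\sum\xi_i=0$. As in \cite{St1}, consider
\[
A=3\sum_id(p,x_i)^2-\sum_{i<j}d(x_i,x_j)^2.
\]
Let $l_i=d(p,x_i)$, and let $\alpha_{ij}$ be the $\kappa$-comparison angles at $p$. The law of cosines gives
\[
A=\sum_il_i^2+2\sum_{i<j}l_il_j\cos\alpha_{ij}+\frac\kappa3\sum_{i<j}l_i^2l_j^2\sin^2\alpha_{ij}+O(\kappa^2).
\]
The three angles sum to at most $2\pi$. Increasing them within $[0,\pi]$ until the sum is $2\pi$ turns the first two terms into the squared length of a planar vector. So those terms have nonnegative sum. The quantity $l_i^2l_j^2\sin^2\alpha_{ij}$ is a polynomial in the distances up to $O(|\kappa|)$, so by Lemma \ref{lem:dist} it equals $|\xi_1\wedge\xi_2|^2+O(\beta^{1/4})$. Therefore
\begin{equation}\label{eq:four}
A\ge\kappa|\xi_1\wedge\xi_2|^2-C\beta^{5/4}.
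\end{equation}

The Euclidean value of $A$ is zero. Its linearization is
\[
L_S(p)=3\sum_iH_S(p,x_i)-\sum_{i<j}H_S(x_i,x_j).
\]
This vanishes if $S=\sym\nabla Z$, because the Euclidean value $|\sum(x_i-p)|^2$ is at its minimum. By the normal coordinate expansion, any polynomial $S$ of degree at most two is a symmetric gradient plus $-\frac13P(\cdot,y,y,\cdot)$, where $P$ is its linearized curvature tensor. For this last term, $H_S(0,\xi_i)=0$ and $H_S(\xi_i,\xi_j)=-\frac13P(\xi_1,\xi_2,\xi_2,\xi_1)$. Taylor's theorem now gives, for smooth $S$ and $|\xi_i|\le3\sigma$,
\begin{equation}\label{eq:taylor}
L_S(0)=\cK S(0)(\xi_1,\xi_2)+O(\sigma^5\|S\|_{C^3}).
\end{equation}

Integrate \eqref{eq:four} against $\varphi(p)\,dp$, and average over $\xi_1\in B(\sigma e_1,\sigma^2)$ and $\xi_2\in B(\sigma e_2,\sigma^2)$. Each of the six pairs of points then has a distribution of density at most $C\sigma^{-6}\|\varphi\|_{C^0}$. By Lemma \ref{lem:dist}, we may replace $A$ by $L_h(p)$ at a cost of $C\sigma^{-6}\beta^{33/32}\|\varphi\|_{C^0}$. We have $\int\varphi L_h=L_S(0)$ for $S(y)=\int\varphi(p)h(p+y)\,dp$, and $\|S\|_{C^3}\le C\beta\|\varphi\|_{C^3}$ near the origin. Using \eqref{eq:taylor} and dividing by $\sigma^4$, we get
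\[
\langle\cK h(e_1,e_2)-\kappa,\varphi\rangle\ge-C\big(\sigma\beta+\sigma^{-10}\beta^{33/32}\big)\|\varphi\|_{C^3}.
\]
Take $\sigma=\beta^{1/352}$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:lin}(c)]
Let $\sigma=\beta^{1/20}$. If $\sigma>r$, the last term of the estimate exceeds one and $F'=\id$ will do. So assume $\sigma\le r$.

By (a), the tensor $P=j_\sigma*\cR h-KI$ satisfies $P\ge-C\sigma^{-5}\beta^{3/2}=-C\beta^{5/4}$ on $B_{3r}$. Hence $|P|\le C(\tr P+C\beta^{5/4})$. Applying (a) to the nonnegative function $\varphi-j_\sigma*1_{B_{3r}}$ gives
\[
\int_{B_{3r}}\tr P\le\langle\tr\cR h-3K,\varphi\rangle+C\beta^{5/4}\|\varphi\|_{C^2}.
\]
Let $S=j_\sigma*v$. By \eqref{eq:v}, $\cR S=-P-KI+O(\sigma^{-5}\beta^2)$. Let $Z$ be given by \eqref{eq:SV} for $S$ on $B_{3r}$, and put $Z'=j_\sigma*Z$ on $B_{2r}$. Then $|\nabla Z'|\le C\sigma^{-3/2}\beta\le C\beta^{9/10}$.

Write $E$ for the right side of the estimate in (c), allowing its constants to grow. We have shown that $j_\sigma*S-2\sym\nabla Z'$ has quadratic mean at most $E$ on $B_{2r}$. Interpolating between $L^{4/3}$ and $L^{12/5}$ in Lemma \ref{lem:harm} gives
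\[
\|v-j_\sigma*S\|_{L^2(B_{2r})}\le C\sigma^{1/4}\beta=C\beta^{81/80}.
\]
Set $F'=F-Z'$ and $v'=\langle dF',dF'\rangle_{g_0}-I$. Then
\[
v'=v-2\sym\nabla Z'+O\big(|\nabla Z'|(|h|+|\nabla\psi|+|\nabla Z'|)\big),
\]
so $v'$ also has quadratic mean at most $E$.

It remains to control the orientation. We have $\mathbf e(F')\le|v'|$ where $\det dF'>0$, and $\mathbf e(F')\le|v'|+2$ elsewhere. We claim that $\det dF'>0$ at every Lebesgue point $y\in B_{2r}$ of $dF$ with $(|v|^21_{B_{1/2}})^*(y)\le c$. By the maximal inequality in $L^{6/5}$, the remaining points have measure at most $C\beta^{12/5}$, so the claim finishes the proof.

On $B(y,s)$, $s\le1/4$, the map $F$ is within $C\eps$ of its Euclidean harmonic replacement, in quadratic mean of the gradient. A Euclidean harmonic map with $dF\in O(3)$ is affine, since $\Delta|dF|^2=2|\nabla^2F|^2$. By compactness, if $c$ and $\eps$ are small, then $dF$ is within $1/100$ of some $Q_s\in O(3)$ in quadratic mean on $B(y,s/2)$. The matrices $Q_s$ and $Q_{s/2}$ are close, so they have the same determinant. Also $Q_{1/4}$ is close to $I$. Letting $s\to0$ shows that $dF(y)$ is within $1/100$ of $SO(3)$. As $\nabla Z'$ is small, the claim follows.
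\end{proof}

\section{Pinching for Ricci flows from almost Euclidean initial data}\label{sec:pinch}

We first construct the flow. In the setting of Theorem \ref{thm:local}, enlarge $\Omega$ slightly and double a smooth compact domain containing it. We may then regard $\Omega$ as an open subset of a closed manifold $(M,\bar g)$, and it suffices to prove the curvature bounds on compact subsets of $\Omega$. We set $g_0=\bar g$ outside $\Omega$. In the setting of Theorem \ref{thm:global} we take $M=\Omega=X$. After rescaling, $\bar g$ is as in Theorem \ref{thm:simon}.

By mollification, choose smooth metrics $g_{0,i}\to g_0$ in $L^2$ with $|g_{0,i}-\bar g|\le C\eps$. A subsequence of their Ricci--DeTurck flows $g_i(t)$ converges smoothly on $M\times(0,1]$ to a flow $g(t)$. For a fixed smooth $\hat g$ with $|\hat g-\bar g|\le\delta$, equation \eqref{eq:RDT} and integration by parts give $\frac d{dt}\int|g_i-\hat g|^2\le C(\hat g)$. Taking $\hat g$ close to $g_0$ in $L^2$, we find
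\begin{equation}\label{eq:L2}
g(t)\to g_0\quad\text{in }L^2\text{ as }t\to0.
\end{equation}

Let $\tilde g(t)=\chi_t^*g(t)$ be the associated Ricci flow, with $\chi_1=\id$. By \eqref{eq:drift}, the $\chi_t$ converge uniformly to a continuous surjection $\chi$. The failure of the curvature bound is measured by
\[
\ell=(K-\lambda_1)_++(\kappa-k_1)_+,
\]
where the second term is present only in the Alexandrov case. Our goal in this section is the following estimate for $\tilde g$.

\begin{proposition}\label{prop:pinch}
For each $N\ge1$ there is $C_N$ such that the following holds if $\eps$ is small in terms of $N$. Let $\Omega_0\subset\Omega$ be compact. For every sufficiently small $T$ there is $\Lambda<\infty$ such that, with
\[
\cM(p,s)=\Lambda+\sum_{j\ge0,\ 4^js\le T}4^{-Nj}|R|(p,4^js),
\]
we have
\[
\ell(p,s)\le C_N\min\{\eps,s\cM(p,s)\}^\theta\,\cM(p,s)\qquad\text{whenever }\chi(p)\in\Omega_0,\ s\le T.
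\]
\end{proposition}

Choose $r_0>0$ so small that $|K|r_0^2\le\eps$ and that the following holds for $x\in\Omega_0$ and $\rho\le r_0$. After rescaling $\rho$ to $10$, the ball $B_{30}$ in normal coordinates at $x$ lies in $\Omega$. On it, $\bar g$ is $\eps$-close to $I$ in $C^{40}$, and $d$ is $(1+C\eps)$-bilipschitz to the Euclidean distance. Define the \emph{flatness}
\[
\beta(x,\rho)=\eps(\rho/r_0)^2+\inf_{F}\Big(\fint_{B_{\bar g}(x,\rho)}\mathbf e(F)^2\Big)^{1/2},
\]
where $F$ ranges over $W^{1,2}$ maps to $\R^3$. Taking normal coordinates for $F$ shows that $\beta(x,\rho)\le C\eps$. The first lemma replaces an almost optimal $F$ by a smooth chart.

\begin{lemma}\label{lem:chart}
Rescale so that $\rho=10$, and let $\beta=\beta(x,\rho)$. There is a diffeomorphism $\Phi$ of $\R^3$, equal to the identity outside $B_{10}$, such that $\dist(d\Phi,SO(3))\le C\eps$ and
\[
\|\Phi_*g_0-I\|_{L^2(B(\Phi(0),1))}\le C\beta.
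\]
\end{lemma}
\begin{proof}
Choose $F$ with $\|\mathbf e(F)\|_{L^2(B_{10})}\le C\beta$. Since $\dist(dF,SO(3))\le2\mathbf e(F)+C\eps$, we may compose with a rigid motion and assume, by \eqref{eq:FJM}, that $\|F-\id\|_{W^{1,2}}\le C\eps$. Cut off $F-\id$ between $B_8$ and $B_9$. Then $F$ is defined on $\R^3$, and $f=\dist(dF,SO(3))$ has $L^2$ norm at most $C\eps$.

Let $W=\{(f^2)^*>L^2\eps^2\}$, where $L$ is a large universal constant. Then $|W|\le CL^{-2}$, so $W$ contains no ball of radius $1/4$. Balls of radius at least one do not contribute to the definition of $W$, and on $B_8$ we have $f\le2\mathbf e(F)+C\eps$. The weak $L^1$ maximal inequality therefore gives
\begin{equation}\label{eq:W}
|W\cap B_6|\le C\beta^2/\eps^2.
\end{equation}

For small $\tau>0$, choose a smooth function $\varrho$ with $|\nabla\varrho|\le1$ and $\tau\le\varrho-\dist(\cdot,\R^3\setminus W)\le3\tau$. Define
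\[
\Phi(y)=\int F(y+\varrho(y)z)\,j_1(z)\,dz.
\]
This map is smooth and equals the identity outside $B_{10}$. The ball $B(y,\varrho(y))$ meets $\R^3\setminus W$. So by \eqref{eq:FJM}, $dF$ is within $C\eps$ of a rotation $Q$ in mean on this ball. Since $\int zj_1=0$,
\[
d\Phi(y)-Q=\int\big(dF(y+\varrho z)-Q\big)(I+z\otimes d\varrho)\,j_1(z)\,dz=O(\eps).
\]
Thus $\Phi$ is a proper local diffeomorphism of $\R^3$, hence a diffeomorphism.

As $\tau\to0$, $d\Phi\to dF$ almost everywhere outside $W$. On $W\cap B_6$ we have $\mathbf e(\Phi)\le C\eps$. By \eqref{eq:W} and dominated convergence, $\|\mathbf e(\Phi)\|_{L^2(B_6)}\le C\beta$ for small $\tau$. This implies the claim.
\end{proof}

Fix a cutoff $\eta\in C_c^\infty(B_{1/20};[0,1])$ with $\eta=1$ on $B_{1/40}$. Let $\Gamma_{y,r}$ be $\eta$ times the Euclidean heat kernel centered at $y$ at time $r^2$.

\begin{lemma}\label{lem:linear}
Let $I+h(t)$ be a smooth Ricci--DeTurck flow on $B_1\times[0,1]$ with background $I$. Suppose that $t^{m/2}|\partial^mh|\le\delta$ for $m\le20$, and that $\|h(0)\|_{L^2}\le\beta\le1$. Let $r\le1/400$ and $|y|\le4r$. Then $|h(y,r^2)|\le Cr^{-C}(\beta+e^{-c/r})$, and for unit vectors $e,e_1,e_2$,
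\begin{align*}
\big|\Ric(e,e)(y,r^2)-\langle\cR h(0)(e,e),\Gamma_{y,r}\rangle\big|&\le Cr^{-C}(\beta^{3/2}+e^{-c/r}),\\
\big|\Rm(e_1,e_2,e_2,e_1)(y,r^2)-\langle\cK h(0)(e_1,e_2),\Gamma_{y,r}\rangle\big|&\le Cr^{-C}(\beta^{3/2}+e^{-c/r}).
\end{align*}
\end{lemma}
\begin{proof}
Let $\omega(z)=e^{-|z|/r}$, and let $\eta_0\in C_c^\infty(B_1)$ equal one on $B_{1/2}$. Multiplying \eqref{eq:RDT} by $h\eta_0^2\omega$ gives
\[
\frac d{dt}\int|h|^2\eta_0^2\omega+\int|\partial h|^2\eta_0^2\omega\le Cr^{-2}\int|h|^2\eta_0^2\omega+Ce^{-c/r}.
\]
Hence
\[
\int_0^{r^2}\int_{B_{1/2}}(|h|^2+|\partial h|^2)\,\omega\le CE,\qquad\text{where }E=\beta^2+e^{-c/r}.
\]
We may assume $E\le1$, since otherwise the lemma is trivial.

Put $\hat h=e^{r^2\Delta}(\eta h(0))$. For $\phi\in C_c^\infty(B_{5r})$, let $\phi_t=e^{(r^2-t)\Delta}\phi$. Then $|\phi_t|+|\nabla\phi_t|\le C\|\phi\|_{C^1}\omega$ for $0\le t\le r^2$. Differentiate $\int\eta h\phi_t$ in time, using
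\[
(\partial_t-\Delta)h=\partial\big(O(|h||\partial h|)\big)+O(|\partial h|^2).
\]
The terms involving derivatives of $\eta$ are supported where $\omega\le e^{-c/r}$. We obtain
\[
\Big|\int(h(r^2)-\hat h)\phi\Big|\le CE\|\phi\|_{C^1}.
\]
Also $|\partial^{20}(h(r^2)-\hat h)|\le Cr^{-20}$. Convolving at scale $rE^{1/24}$ with a kernel whose moments of orders $1$ to $19$ vanish, we deduce
\[
\|h(r^2)-\hat h\|_{C^2(B_{4r})}\le Cr^{-C}E^{3/4}.
\]
Since $\|\hat h\|_{C^2}\le Cr^{-C}\beta$, this bounds $h(r^2)$ in $C^2$ and shows that the nonlinear terms in the curvature are within the stated error. Finally, $\cR\hat h(y)$ and $\langle\cR h(0),\Gamma_{y,r}\rangle$ differ only by terms containing derivatives of $\eta$, which are $O(r^{-C}e^{-c/r^2})$. The same holds for $\cK$.
\end{proof}

\begin{lemma}\label{lem:scale}
Let $x=\chi(p)\in\Omega_0$, $A\ge1$ and $Ar\le r_0$. Put
\[
\mathcal E=CA^C\big(\beta(x,Ar)^{1+\theta}+e^{-cA}\big).
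\]
Then
\[
r^2\ell(p,r^2)\le\mathcal E,\qquad\beta(x,r)\le Cr^2\big(|R|(p,r^2)+\eps r_0^{-2}\big)+\mathcal E.
\]
\end{lemma}
\begin{proof}
For $A\le4000$ both estimates are trivial once $C$ is large. Otherwise rescale so that $Ar=10$. Then $r\le1/400$. Extend the map $\Phi$ of Lemma \ref{lem:chart} by the identity to $M$. In the chart $\Phi-\Phi(0)$, condition \eqref{eq:chart} holds with $C\beta(x,Ar)$ in place of $\beta$.

Interpolate between $I$ and $\bar g$ on $B_{20}\setminus B_{10}$ to get a background $\bar g'$ that equals $I$ on $B_{10}$. Theorem \ref{thm:simon} gives Ricci--DeTurck flows $g_i'(t)$ with background $\bar g'$, starting from $\Phi_*g_{0,i}$. By uniqueness of the smooth Ricci flow, $g_i'(t)$ is isometric to $g_i(t)$. The point $z=\chi_{r^2}(p)$ is within $r$ of $x$. So by \eqref{eq:drift} for both flows, the isometry at time $r^2$ sends $z$ to a point $y_i$ with $|y_i-\Phi(0)|\le4r$.

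Apply Lemma \ref{lem:linear} to $g_i'$ at $y_i$, and let $i\to\infty$ along a subsequence on which $y_i\to y$. Up to errors of size $\mathcal E$, the curvature of $g(r^2)$ at $z$ is the linearized curvature of $h=\Phi_*g_0-I$ tested against $\Gamma_{y,r}$. We have $\int\Gamma_{y,r}=1+O(e^{-c/r})$ and $\|\Gamma_{y,r}\|_{C^3}\le Cr^{-C}$. Parts (a) and (b) of Proposition \ref{prop:lin} now give the first estimate. Part (c) with $\varphi=Cr^3\Gamma_{y,r}$ gives the second, because $\Phi$ maps $B_{\bar g}(x,r)$ into $B(\Phi(0),2r)$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:pinch}]
In this proof $C$ may depend on $N$. Let $x=\chi(p)$, $b=2N+2$, and $\sqrt T\le\eps r_0$. For $r\le r_0$ define
\[
\hat\beta(r)=\max\{2^{-bj}\beta(x,2^jr):j\ge0,\ 2^jr\le r_0\}\le C\eps.
\]
Fix $\vartheta\in(0,1/3]$, small in terms of $N$. For $r\le\sqrt T$, let $A$ be the largest power of two with $A\le\hat\beta(r)^{-\vartheta}$. Since $\hat\beta(r)\ge\eps(r/r_0)^2\ge(r/r_0)^3$, we have $Ar\le r_0$. Moreover $\beta(x,Ar)\le A^b\hat\beta(r)$. So for $\vartheta$ small, the error in Lemma \ref{lem:scale} satisfies $\mathcal E\le C\hat\beta(r)^{1+\theta/2}$.

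Take $\Lambda=1/T+1/r_0^2$. For $r\le\sqrt T$ we obtain
\begin{align}
r^2\ell(p,r^2)&\le C\hat\beta(r)^{1+\theta/2},\label{eq:ell}\\
\beta(x,r)&\le Cr^2\big(|R|(p,r^2)+\Lambda\big)+\tfrac12\hat\beta(r),\label{eq:rec}
\end{align}
where we used $C\hat\beta^{\theta/2}\le1/2$ for small $\eps$. For $\sqrt T<r\le r_0$ we have simply $\beta(x,r)\le\Lambda r^2$. Insert these bounds at the scales $2^jr$ into the definition of $\hat\beta(r)$. As $2^{-bj}\hat\beta(2^jr)\le\hat\beta(r)$, the last term of \eqref{eq:rec} is absorbed, and
\[
\hat\beta(r)\le Cr^2\cM(p,r^2).
\]
Combine this with \eqref{eq:ell} and $\hat\beta\le C\eps$.
\end{proof}

\section{Behavior of synthetic curvature bounds under the Ricci flow}\label{sec:flow}

We now work on the Ricci flow $\tilde g(t)$, $t\in(0,T]$, where $T$ is small and in particular $T|K|\le\delta$. Define
\[
\zeta=1\quad\text{if }K\ge0,\qquad\zeta=1+t(R+8|K|)\quad\text{if }K<0.
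\]
By \eqref{eq:curv}, $|\zeta-1|\le C\delta$. Put
\[
\Xi=(\lambda_1-K\zeta)_-+(k_1-\kappa\zeta)_-,
\]
again with the second term only in the Alexandrov case. The results of the introduction rest on the following statement.

\begin{proposition}\label{prop:main}
For every $m$, we have $\Xi=O(t^m)$ uniformly on the set where $\chi$ takes values in a given compact subset of $\Omega$. If $\Omega=M$, then $\Xi\equiv0$.
\end{proposition}

We pair the curvature with the positive solution of the equation adjoint to $\square-V$:
\[
-\partial_tu=\Delta u+(V-R)u=\Delta u-2\lambda_1u,\qquad u(\cdot,T)=1.
\]
Write $d\nu_t=u\,d\mathrm{vol}_{\tilde g(t)}$. For a smooth weight $\omega$ and a Lipschitz function $f$,
\begin{equation}\label{eq:dual}
\frac d{dt}\int f\omega\,d\nu_t=\int\omega\,(\square-V)f\,d\nu_t+\int f\big(\partial_t\omega+\Delta\omega+2\langle\nabla\omega,\nabla\log u\rangle\big)\,d\nu_t
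\end{equation}
in the sense of distributions.

\begin{lemma}\label{lem:harnack}
We have $(t/T)^{1/4}\le u\le(T/t)^{1/4}$ and $t|\nabla\log u|^2\le1$. There is a universal constant $C_*$ such that $\nu_s\le C_*\nu_{4s}$ as measures whenever $4s\le T$.
\end{lemma}
\begin{proof}
The first bound follows from $|\lambda_1|\le C\delta/t$ and the maximum principle. The potential $-2\lambda_1$ has gradient at most $C\delta t^{-3/2}$, and by approximation we may assume that it is smooth. For $f=\log u$ and $Y=t|\nabla f|^2$, Bochner's formula gives
\[
-\partial_tY\le\Delta Y+2\langle\nabla f,\nabla Y\rangle+t^{-1}\big(-Y+C\delta Y+C\delta\sqrt Y\big).
\]
Since $Y=0$ at time $T$, the maximum principle gives $Y\le1$.

On $[s,4s]$ the metrics are uniformly equivalent. Let $\mu$ be a fixed probability measure given by a bump function on $B_{\tilde g(4s)}(p,\sqrt s)$. By \eqref{eq:curv}, its density with respect to $\mathrm{vol}_{\tilde g(t)}$ has gradient of $L^1$ norm at most $Cs^{-1/2}$. Integrating $-\partial_tf=\Delta f+|\nabla f|^2-2\lambda_1$ against $\mu$ gives $|\frac d{dt}\int f\,d\mu|\le C/s$. Also $|f(p,t)-\int f\,d\mu|\le C$. Hence $u(p,s)\le Cu(p,4s)$.
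\end{proof}

Fix $N$ with $4^N\ge2C_*$, so that $C_N$ is now universal. Let $\varphi_0\in C_c^\infty(\Omega;[0,1])$, and let $\Omega_0\subset\Omega$ be a compact neighborhood of its support. Put $\varphi=\varphi_0\circ\chi_t$ and $\omega=\varphi^{16}$. For small $T$, Proposition \ref{prop:pinch} applies wherever $\varphi\ne0$. By Theorem \ref{thm:simon},
\begin{equation}\label{eq:cut}
|\nabla\varphi|\le C',\qquad|\partial_t\varphi|+|\Delta\varphi|\le C't^{-1/2}.
\end{equation}

\begin{lemma}\label{lem:L1}
We have
\[
\sup_{0<s\le T}\int(|\Rm|+1)\,\omega\,d\nu_s<\infty\qquad\text{and}\qquad\liminf_{s\to0}\int\ell\,\omega\,d\nu_s=0.
\]
\end{lemma}
\begin{proof}
Let $z(s)=\sup_{s\le t\le T}\int(|\Rm|+1)\,\omega\,d\nu_t$, which is finite for each $s>0$. For $f=R$ or $f=1$, the last term of \eqref{eq:dual} is bounded in absolute value by
\[
C't^{-1/2}\int(|\Rm|+1)\varphi^{14}\,d\nu_t\le C't^{-3/4}z(t)+C'.
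\]
Here we separated the region $\varphi\ge t^{1/8}$ from its complement, and on the complement used $(|\Rm|+1)u\le C't^{-5/4}$. By Lemma \ref{lem:super} and $|V|\le C|\Rm|$, both
\begin{equation}\label{eq:two}
\int R\,\omega\,d\nu_s+\int_s^T\!\!\int D\,\omega\,d\nu_t\,dt\qquad\text{and}\qquad\int\omega\,d\nu_s
\end{equation}
are at most $J(s):=C'+C'\int_s^Tt^{-3/4}z(t)\,dt$.

For $s\le t$, \eqref{eq:cut} gives $\omega(\cdot,s)\le2^{16}\omega(\cdot,t)+C't^8$. Together with Lemma \ref{lem:harnack}, this yields
\[
\int|R|(\cdot,4^js)\,\omega(\cdot,s)\,d\nu_s\le C_*^j\big(Cz(s)+C'\big).
\]
Summing with the weights $4^{-Nj}$, we obtain
\begin{equation}\label{eq:M}
\int\cM\,\omega\,d\nu_s\le Cz(s)+C'J(s).
\end{equation}
It is important that the coefficient of $z(s)$ is universal.

Every $\lambda_i+\ell+|K|$ is nonnegative, so $|\Rm|\le C(R+4\ell+4|K|)$. By \eqref{eq:two}, \eqref{eq:M} and the bound $\ell\le C\eps^\theta\cM$,
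\[
z(s)\le C\eps^\theta z(s)+C'J(s).
\]
For small $\eps$ the first term is absorbed. Gronwall's inequality then bounds $z$, proving the first assertion.

It follows that \eqref{eq:M} is bounded and, by \eqref{eq:two}, that $\int_0^T\int D\omega\,d\nu_t\,dt<\infty$. As $\ell^2\le C(D+K^2)$, there are times $s_i\to0$ with
\[
s_i\int\ell^2\omega\,d\nu_{s_i}\to0.
\]
Let $\gamma>0$. If $\ell>\gamma\cM$ at a point where $\omega\neq0$, then Proposition \ref{prop:pinch} gives $C(s\cM)^\theta>\gamma$, and so $s\ell\ge\gamma(\gamma/C)^{1/\theta}$. Thus on the support of $\omega$,
\[
\ell\le\gamma\cM+C(\gamma)\,s\ell^2.
\]
Hence $\limsup_i\int\ell\omega\,d\nu_{s_i}\le C'\gamma$, and $\gamma$ is arbitrary.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:main}]
Let $f=\lambda_1-K\zeta$. If $K\ge0$, then $(\square-V)(-\zeta)=V\ge\lambda_1\ge f$. If $K<0$, then Lemma \ref{lem:super} gives
\[
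(\square-V)\zeta\ge2\lambda_1+8|K|(1-tV)\ge2\lambda_1+4|K|\ge2f.
\]
In either case, Lemma \ref{lem:super} and Kato's inequality give
\begin{equation}\label{eq:Xi}
(\square-V)\Xi\le3|K|\,\Xi.
\end{equation}
Moreover $\Xi\le\ell+2|K|t|R|$. So by Lemma \ref{lem:L1}, $\int\Xi\omega\,d\nu_t$ is bounded and tends to zero along a sequence of times tending to zero.

If $\Omega=M$, take $\varphi_0=1$. Then \eqref{eq:dual}, \eqref{eq:Xi} and Gronwall's inequality give $\Xi\equiv0$.

In general, take cutoffs $\varphi_1,\varphi_2,\dots$, each supported where the previous one equals one, and all equal to one near the given compact set. Put $y_j(t)=\int\Xi\,(\varphi_j\circ\chi_t)\,d\nu_t$. By \eqref{eq:dual}, \eqref{eq:cut} and \eqref{eq:Xi}, for $j\ge1$ we have
\[
y_{j+1}(t)\le C'_j\int_0^ts^{-1/2}y_j(s)\,ds.
\]
Since $y_1$ is bounded, $y_{j+1}=O(t^{j/2})$. The function $\Xi$ is at most $C'/t$ and has Lipschitz constant at most $C't^{-3/2}$, while $u\ge t^{1/4}$. Therefore $\Xi^4\le C't^{-5}y_{j}$ over the compact set for small $t$. As $j$ is arbitrary, the proposition follows.
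\end{proof}

\begin{proof}[Proof of Theorems \ref{thm:global} and \ref{thm:local}]
After renaming $\delta$, the curvature bounds follow from \eqref{eq:curv}, Proposition \ref{prop:main} and $|\zeta-1|\le C\delta$.

It remains to identify the limit of the distances. They are uniformly bilipschitz to $d_{\bar g}$, so consider a subsequential uniform limit $d_\infty$ of $d_{g(t)}$. We work in a small ball in $\Omega$. By \eqref{eq:L2} and weak lower semicontinuity, $f=d_\infty(x,\cdot)$ satisfies $|df|_{g_0}\le1$ almost everywhere. By (F3), $d_\infty\le d$ on a smaller ball.

Conversely, $f=d(x,\cdot)$ satisfies $|df|_{g(t)}\le1+e_t$, where $e_t\ge0$ tends to zero in $L^1$. The metrics $g(t)$ have a uniform lower Ricci bound on the ball, so their segment inequality gives
\[
\iint\big(|f(y)-f(z)|-d_{g(t)}(y,z)\big)_+\,dy\,dz\le C'\|e_t\|_{L^1}\to0
\]
on a smaller ball. Hence $d\le d_\infty$ there. When $\Omega=M$, the length metrics $d$ and $d_\infty$ agree locally, so they are equal.
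\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:C0}]
The condition $\CD(K,3)$ and the Alexandrov condition are stable under uniform convergence of metrics, also when the bounds only converge \cite{LV,St2,BGP}. Thus each of (b) and (c) implies (a).

Assume (a). The Cheeger energy of a continuous Riemannian metric is quadratic, so the space is $\RCD(K,3)$. It is $\eps$-Euclidean for every $\eps>0$, with $g_0=g$. The flow of \S\ref{sec:pinch} converges uniformly to $g$ by \cite{Sim1}. Hence $(\tilde g(t),\chi)$ is a regularizing Ricci flow for $g$. Such flows are unique up to isometry \cite[Theorem 1.1]{BG}, so we may let $\delta\to0$ in Theorem \ref{thm:global}. This gives (b).

If $K\ge0$, the metrics $g(t)$ give (c) directly. If $K<0$, multiply them by constants tending to one. The sectional case is identical.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:alex}]
Given $\eps$, the set $X_\tau$ is $\eps$-Euclidean for small $\tau$. Indeed, it is covered by almost isometric distance charts \cite{BGP}, and it carries a smooth Riemannian metric almost isometric to $d$ by \cite[\S6]{KMS}. If $X$ has no boundary, its singular set has Hausdorff dimension at most one \cite{BGP}. Now apply Theorems \ref{thm:local} and \ref{thm:global}.
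\end{proof}

\end{document}
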